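\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Global rigidity of Anosov actions of real hyperbolic lattices}
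\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent \textbf{Abstract.}
We prove global rigidity for Anosov actions of lattices in $\Spin(n,1)$, $n\geq 4$. A smooth volume preserving Anosov action on a nilmanifold, whose representation on first homology comes from the ambient Lie group, is smoothly conjugate to an affine action on a torus. Outside one explicit family of highest weights, no invariant measure is needed. The main tool is a vanishing theorem for the first cohomology of rank one lattices with coefficients in a finite-dimensional representation tensored with an arbitrary isometric Banach representation. It also extends Franks' semiconjugacy theorem to actions of these lattices by homeomorphisms.

\tableofcontents

\section{Introduction}\label{introduction}

\noindent Franks and Manning showed that an Anosov diffeomorphism of a torus becomes a linear automorphism after a continuous change of coordinates (\cite{Franks}, \cite{Manning}). This change of coordinates is rarely differentiable, and two Anosov diffeomorphisms rarely share it. The global rigidity problem asks for which groups both defects disappear, so that a smooth action containing an Anosov diffeomorphism must be affine in suitable smooth coordinates.

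The classical positive answers rely on higher rank. Here we treat lattices acting on real hyperbolic space. These groups do not have property (T), and the cocompact ones contain no copy of $\Z^2$. We first describe the problem and the earlier results.

\subsection*{Anosov actions in higher rank}

An action $\alpha$ of a group $\Gamma$ by homeomorphisms of $\T^d=\R^d/\Z^d$ induces a representation $\rho:\Gamma\to\GL(d,\Z)$ on first homology, called its \textit{linear data}. A smooth action is \textit{Anosov} if $\alpha(\gamma_0)$ is an Anosov diffeomorphism for at least one $\gamma_0\in\Gamma$. Smooth will always mean $C^\infty$. As formulated in (\cite{BRHW}, Section 1.1), the problem has two parts. The topological part asks for a continuous map $h$, homotopic to the identity, with
\begin{align}\label{conj}
    h\circ\alpha(\gamma)=\rho(\gamma)\circ h
\end{align}
for all $\gamma$ in a subgroup of finite index. The smooth part asks whether $h$ is a diffeomorphism when $\alpha$ is Anosov.

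For abelian groups without rank one factors, smooth rigidity was proved by Rodriguez Hertz and Wang \cite{RHW}, following \cite{RH} and \cite{FKS}. For lattices in semisimple groups whose simple factors have rank at least two, both parts were settled by Brown, Rodriguez Hertz and Wang, provided that the action lifts to the universal cover (\cite{BRHW}, Theorems 1.3 and 1.7). Earlier results assumed an invariant measure (\cite{KLZ}, \cite{MQ}, \cite{FW}). Lee \cite{Lee} treats higher rank lattices without property (T), and Lee and Maldonado \cite{LM} study volume preserving Anosov actions of higher rank lattices on manifolds not assumed to be nilmanifolds.

\subsection*{Anosov actions in rank one}

Whether lattices in simple groups of rank one share such rigidity is raised in (\cite{Brown}, Remark 10.13). The closest results are local. Fisher and Hitchman obtained local rigidity theorems for lattices with property (T), which covers $\Sp(n,1)$ and $F_4^{-20}$ (\cite{FH1}). Gorodnik, Hitchman and Spatzier showed for many Zariski dense groups that a topological conjugacy between an affine action and a $C^1$-small perturbation is smooth (\cite{GHS}). For $\SO(n,1)$, Fisher constructed affine actions that can be deformed (\cite{Fisher}).

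For real hyperbolic lattices, some condition on the linear data is unavoidable. Many of them surject onto nonabelian free groups (\cite{Lubotzky}), and so inherit all the nonlinear Anosov actions of free groups. We impose the condition that superrigidity supplies automatically in higher rank.

\begin{defn}\label{almost}
    Let $\Gamma$ be a lattice in $G$ and $V$ a finite-dimensional real vector space. A representation $\rho:\Gamma\to\GL(V)$ \textit{almost extends} to a continuous representation $\tau:G\to\GL(V)$ if on a subgroup of finite index we have $\rho(\gamma)=\tau(\gamma)\kappa(\gamma)$, where $\kappa$ is a representation with bounded image commuting with $\tau(G)$.
\end{defn}

\noindent The \textit{highest weights of} $\tau$ are those of the irreducible constituents of its complexification. For the connected group $\Spin(n,1)$ we write them in the usual coordinates $\lambda=(\lambda_1,\lambda_2,\dots)$, whose entries lie either all in $\Z$ or all in $\frac12+\Z$.

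\subsection*{Results}

Our main theorem applies to cocompact and non-cocompact lattices alike. The action need not be close to a linear one, and it is not assumed to lift.

\begin{thm}\label{mainthm}
    Let $\Gamma$ be a lattice in $\Spin(n,1)$, $n\geq4$, and let $\alpha$ be a smooth Anosov action of $\Gamma$ on a compact nilmanifold $M$. Assume that the representation of $\Gamma$ on $H_1(M,\R)$ almost extends to $\tau$, and that one of the following holds.
    \begin{itemize}
        \item[(a)] No highest weight of $\tau$ has $\lambda_2=\frac12$.
        \item[(b)] The action preserves a Borel probability measure of full support.
    \end{itemize}
    Then $M$ is a torus, and a smooth diffeomorphism homotopic to the identity conjugates $\alpha$ to an affine action, which is linear on a subgroup of finite index.
\end{thm}

\begin{rmk}
    Every half-integral highest weight occurs in a linear Anosov action of a cocompact lattice, and also of a non-cocompact one (see the appendix). The weights excluded in (a) form the single family $(\lambda_1,\frac12,\dots,\frac12,\pm\frac12)$. In particular, there are word hyperbolic groups without property (T) which have globally rigid linear Anosov actions.
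\end{rmk}

\noindent The topological part of the problem can be treated in every group of rank one, without any hyperbolicity. Let $G=NAK$ be a connected linear simple Lie group of real rank one, and let $H$ be the generator of $\mf a$ whose smallest eigenvalue on $\mf n$ is $1$. We set
\begin{align*}
    w(\tau)\coloneqq\text{the smallest eigenvalue of $H$ on } H^1(\mf n,V).
\end{align*}
This number is given explicitly by Kostant's theorem, see (\ref{table}). For $\Spin(n,1)$ with $n\geq4$ it is the minimum of $\lambda_2-1$ over the highest weights.

\begin{thm}\label{topthm}
    Let $\Gamma$ be a lattice in $G$, and assume that $\rho:\Gamma\to\GL(d,\Z)$ almost extends to $\tau$ with $w(\tau)>0$. Let $\alpha$ be an action of $\Gamma$ by homeomorphisms of a compact connected Hausdorff space $M$, and let $h_0:M\to\T^d$ be a continuous map such that $h_0\circ\alpha(\gamma)$ is homotopic to $\rho(\gamma)\circ h_0$ for every $\gamma$. Then $h_0$ is homotopic to a map $h$ satisfying
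    \begin{align*}
        h\circ\alpha(\gamma)=\rho(\gamma)\circ h+b_\gamma,\qquad \gamma\in\Gamma,
    \end{align*}
    with constants $b_\gamma\in\T^d$ that vanish on a subgroup of finite index.
\end{thm}

\noindent Taking $M=\T^d$ and $h_0$ the identity gives (\ref{conj}). For lattices in $\Sp(n,1)$, $n\geq2$, and $F_4^{-20}$, every $\rho$ almost extends by superrigidity (see \cite{FH2}, Section 3). The condition $w(\tau)>0$ then excludes only three highest weights for $\Sp(n,1)$ and two for $F_4^{-20}$.

Behind both theorems is the following vanishing result.

\begin{thm}\label{cohthm}
    Let $\Gamma$ be a lattice in $G$, and assume that $\rho:\Gamma\to\GL(V)$ almost extends to $\tau$ with $w(\tau)>0$. Then $H^1(\Gamma,V\otimes E)=0$ for every Banach space $E$ on which $\Gamma$ acts by linear isometries.
\end{thm}

\noindent For cocompact lattices and $E=\R$, this is contained in a theorem of Raghunathan \cite{Rag1}, whose method was extended to Hilbert spaces by Fisher and Hitchman \cite{FH2}. An action without an invariant measure leads instead to a space of continuous functions, where the Bochner method does not apply. The answer is also different. For cocompact lattices in $\Spin(n,1)$, $n\geq4$, Hilbert coefficients need only $\lambda_2>0$, while vanishing for all Banach spaces fails when $0<\lambda_2\leq1$ (Propositions \ref{hilbert} and \ref{sharp}).

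To prove Theorem \ref{cohthm}, we restrict an equivariant map on $G/K$ to a horosphere and extend it back by an averaging operator. As the horosphere recedes, the derivative of the extension decays exponentially at the rate $w(\tau)$. The same operator controls the cusps. Contracting forms along the geodesic flow is an idea from Pansu's work on $L^p$-cohomology \cite{Pansu}. The elimination of components by weight is familiar from the prolongation of overdetermined systems \cite{BCEG} and from Rumin's complex (see \cite{PR}). The estimate in the cusps plays the role of Shalom's integrability theorem for rank one lattices \cite{Shalom}. Smoothness of the conjugacy comes from Bony's paralinearization \cite{Bony}.

Theorem \ref{mainthm} leaves open the case where some highest weight has $\lambda_2=\frac12$ and no invariant measure of full support is given. We do not treat $n=2$ or $n=3$, where $w(\tau)$ is always negative.

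\subsection*{Organization of the paper}

Section \ref{preliminaries} fixes notation and computes $w(\tau)$. The extension operator is constructed in Section \ref{horospheres}, and Section \ref{vanishing} uses it to prove the vanishing theorems. Section \ref{regularity}, which is independent of the earlier sections, deals with smoothness of conjugacies. Theorems \ref{topthm} and \ref{mainthm} are proved in Section \ref{conclusion}, and the appendix provides examples.

\section{Preliminaries}\label{preliminaries}

\subsection*{Norms on the symmetric space}

Let $G$ be a connected linear simple Lie group of real rank one, with Cartan decomposition $\mf g=\mf k\oplus\mf p$ and $H\in\mf p$ as above. Put $a_t=\exp(tH)$, $X=G/K$ and $o=eK$. The group $S=NA$ acts simply transitively on $X$. The sets $Na_to$ are horospheres, and they move towards their common centre as $t\to+\infty$.

Let $\Gamma$ be a lattice, and assume for now that $\rho=\tau\kappa$ on all of $\Gamma$. By the unitary trick, $V$ has an inner product for which $\tau(K)$ and $\kappa(\Gamma)$ are orthogonal and $\tau(\mf p)$ is symmetric. Given an isometric representation $\pi$ of $\Gamma$ on a real Banach space $E$, we let $\Gamma$ act on $W\coloneqq V\otimes E$ by $\rho\otimes\pi$. We norm $W$ by
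\begin{align*}
    |v|=\sup\lbrace |(1\otimes\ell)v| : \ell\in E^*,\ \|\ell\|\leq1\rbrace,
\end{align*}
and let endomorphisms of $V$ act on the first factor. Each point $p=go$ of $X$ defines another norm $|v|_p\coloneqq|\tau(g)^{-1}v|$, and
\begin{align}\label{invariance}
    |\gamma v|_{\gamma p}=|v|_p,\qquad\gamma\in\Gamma.
\end{align}
Norms at points a bounded distance apart are uniformly equivalent. For a smooth map $f:X\to W$, we write $|df|_p$ for the norm of $df_p$ as an operator from $T_pX$ to $(W,|\cdot|_p)$.

\subsection*{Weights}

Let $C^q=\Lambda^q\mf n^*\otimes V$, with differential $\partial$, be the complex computing $H^*(\mf n,V)$. The eigenvalues of $H$ will be called \textit{weights}, and a subscript $j$ denotes the component of weight $j$. The weights on $\mf n^*$ are $-1$ and possibly $-2$, and $\partial$ preserves weights.

Choose a Cartan subalgebra containing $H$, and positive roots which are nonnegative on $H$. Consider an irreducible complex representation of highest weight $\lambda$. By (\cite{Kostant}, Theorem 5.14), its $N$-fixed vectors have weight $\lambda(H)$, and its first $\mf n$-cohomology is the sum of the irreducible modules for the centralizer of $H$ with highest weights
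\begin{align*}
    \lambda-(\langle\lambda,\beta^\vee\rangle+1)\beta,
\end{align*}
where $\beta$ runs through the simple roots with $\beta(H)\neq0$. These roots have $\beta(H)=1$. Hence
\begin{align}\label{kostant}
    w(\tau)=\min_{\lambda,\beta}\big(\lambda(H)-\langle\lambda,\beta^\vee\rangle-1\big),
\end{align}
with $\lambda$ running through the highest weights of $\tau$. In particular, all weights of $V^N$ exceed $w(\tau)$, and $V^G=0$ if $w(\tau)>-1$. For a single highest weight, the formula gives
\begin{align}\label{table}
\begin{array}{l|l|l}
    G & \lambda & w(\tau)\\ \hline
    \Spin(n,1),\ n\geq4 & (\lambda_1,\lambda_2,\dots) & \lambda_2-1\\
    \SU(n,1),\ n\geq2 & (\lambda_0,\dots,\lambda_n) & \min(\lambda_1-\lambda_n,\lambda_0-\lambda_{n-1})-1\\
    \Sp(n,1),\ n\geq2 & (\lambda_1,\dots,\lambda_{n+1}) & \lambda_1+\lambda_3-1\\
    F_4^{-20} & \sum m_i\omega_i & 2m_1+4m_2+3m_3+m_4-1.
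\end{array}
\end{align}
The fundamental weights $\omega_i$ are numbered as in Bourbaki. There is only one root $\beta$ in each row but the second.

\subsection*{Two facts on linear data}

\begin{lem}\label{zariski}
    If $\rho$ almost extends to $\tau$, then the Zariski closure of $\rho(\Gamma)$ contains $\tau(G)$.
\end{lem}

\begin{proof}
    We may assume that $\rho=\tau\kappa$ and that $\tau$ is nontrivial. Let $L$ be the Zariski closure of the set of pairs $(\tau(\gamma),\kappa(\gamma))$ in $\GL(V)\times\operatorname{O}(V)$. By the Borel density theorem, its Lie algebra projects onto $\tau(\mf g)$. By Levi's theorem, it contains a subalgebra projecting isomorphically onto $\tau(\mf g)$. This subalgebra is simple and noncompact, so its second projection is zero. Thus $L$ contains $\tau(G)\times\lbrace1\rbrace$, and the lemma follows by multiplying the two coordinates.
\end{proof}

\begin{lem}\label{spinorial}
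    Let $G=\Spin(n,1)$, and let $\rho$ almost extend to $\tau$. If $\tau$ has a highest weight with integer entries, then every $\rho(\gamma)$ has an eigenvalue of modulus one.
\end{lem}

\begin{proof}
    The element $2H$ is the standard semisimple generator of a subalgebra $\mf{so}(2,1)\cong\mf{sl}(2,\R)$. It has the even eigenvalue $2\lambda_1$ on $V$, and hence also the eigenvalue $0$. After replacing $\gamma$ by a power, we have $\rho(\gamma)=\tau(\gamma)\kappa(\gamma)$. The moduli of its eigenvalues are then the eigenvalues of $\tau(a_t)$, where $a_t$ is conjugate to the hyperbolic Jordan component of $\gamma$.
\end{proof}

\section{Extension from a horosphere}\label{horospheres}

\noindent In this section $w=w(\tau)$ may have either sign. We construct an operator which turns functions on $N$ into functions on $X$, such that only weights $\geq w$ contribute to the derivative of the result.

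\subsection*{Test chains}

For a smooth $W$-valued $q$-form $\eta$ on $N$, define $\eta^\flat:N\to C^q\otimes E$ by
\begin{align*}
    \eta^\flat(y)(Y_1,\dots,Y_q)=\tau(y)^{-1}\eta_y(Y_1,\dots,Y_q),
\end{align*}
where elements of $\mf n$ are viewed as left invariant vector fields. Let $Y_i$ be a basis of $\mf n$ consisting of eigenvectors of $H$, with dual basis $\theta^i$. The invariant formula for the exterior derivative gives
\begin{align}\label{flatd}
    (d\eta)^\flat=(\partial+\nabla)\eta^\flat,\qquad \nabla\coloneqq\sum_i\theta^i\wedge Y_i.
\end{align}
Here $\partial$ acts pointwise and preserves weights, while the differential operator $\nabla$ strictly lowers them.

A \textit{test $q$-chain} is a function $\phi\in C_c^\infty(N,(C^q)^*)$. Its component of weight $j$ is its restriction to $C^q_j$. Test chains pair with forms by
\begin{align*}
    \langle\phi,\eta\rangle=\int_N\phi(y)\big(\eta^\flat(y)\big)\,dy\in E.
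\end{align*}
Integration by parts defines an operator $b=\partial^\top+\nabla^\top$ on test chains, with $\langle b\psi,\eta\rangle=\langle\psi,d\eta\rangle$ and $b^2=0$. The operator $\nabla^\top$ strictly raises weights. Neither test chains nor $b$ depend on $E$.

\begin{lem}\label{elimination}
    Let $\phi$ be a test $0$-chain which has only weights $\geq w$ and annihilates the constant functions $N\to V$. Then $\phi=b\psi$ for a test $1$-chain $\psi$ which has only weights $\geq w$.
\end{lem}

\begin{proof}
    The $V^*$-valued function $\phi(y)\tau(y)^{-1}$ has integral zero, so it is the divergence of a compactly supported $V^*$-valued vector field. This means that $\phi=b\psi$ for some test $1$-chain $\psi$.

    Let $j$ be the lowest weight occurring in $\psi$, and suppose $j<w$. The component of weight $j$ in the equation $b\psi=\phi$ is $\partial^\top\psi_j=0$. Since $H^1(\mf n,V)_j=0$, the dual of the complex $C^*_j$ is exact in degree one. Applying a linear right inverse of $\partial^\top$ on its image, we obtain a test $2$-chain $\chi$ of weight $j$ with $\partial^\top\chi=\psi_j$. Then $\psi-b\chi$ has only weights $>j$, and $b(\psi-b\chi)=\phi$. Finitely many such steps remove all weights below $w$.
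\end{proof}

\noindent We view a function $k\in C_c^\infty(N,\End V)$ as a $V$-valued test $0$-chain, so that $\langle k,u\rangle=\int_Nk(y)u^\flat(y)\,dy\in W$ for $u:N\to W$.

\begin{lem}\label{kernel}
    There exists $k\in C_c^\infty(N,\End V)$ which vanishes on $V_j$ for $j<w$, commutes with $\kappa(\Gamma)$, and satisfies $\langle k,v\rangle=v$ for every constant function $v$.
\end{lem}

\begin{proof}
    Consider the vectors $v\in V$ such that $(\tau(y)^{-1}v)_j=0$ for all $y\in N$ and $j\geq w$. They form an $N$-invariant subspace. If it were nonzero, it would contain a nonzero $N$-fixed vector, because $\tau(N)$ is unipotent. But the weights of $V^N$ exceed $w$.

    Thus the test $0$-chains with weights $\geq w$ separate the constant functions. Given a basis $v_i$ of $V$, we can therefore choose such chains $\phi_i$ dual to it, and put $k=\sum_i v_i\otimes\phi_i$. Finally, we average the conjugates of $k$ over the compact closure of $\kappa(\Gamma)$. This preserves the other two properties, since $\kappa(\Gamma)$ commutes with $\tau(G)$.
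\end{proof}

\subsection*{The extension operator}

An element $g=xa_t$ of $S$ acts on $N$ by $g\cdot y=xa_tya_{-t}$. For a $W$-valued form $\eta$ on $N$, let $g^\star\eta$ be the pullback of $\tau(g)^{-1}\eta$ under this map. The operation $g^\star$ commutes with $d$, and $(gg')^\star=g'^\star g^\star$. From $gy=(g\cdot y)a_t$ we get
\begin{align}\label{scaling}
    (g^\star\eta)^\flat_j(y)=e^{-jt}\,\eta^\flat_j(g\cdot y).
\end{align}
Fix $k$ as in Lemma \ref{kernel}. For a smooth function $u:N\to W$, define $Pu:X\to W$ by
\begin{align*}
    Pu(go)\coloneqq\tau(g)\langle k,g^\star u\rangle,\qquad g\in S.
\end{align*}
The operator $P$ fixes constants, commutes with $\kappa\otimes\pi$, and is $S$-equivariant. Consequently, for $\gamma\in\Gamma\cap N$ and $c\in W$,
\begin{align}\label{equivariance}
    u(\gamma y)=\gamma u(y)+c\ \text{ for all }y\quad\Longrightarrow\quad Pu(\gamma p)=\gamma Pu(p)+c\ \text{ for all }p.
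\end{align}

\begin{prop}\label{extension}
    There is a constant $C$ such that for every smooth $u:N\to W$ and every point $p=xa_to$,
    \begin{align*}
        |Pu(p)|_p\leq C\sum_{j\geq w}e^{-jt}\sup_N|u^\flat_j|,\qquad
        |dPu|_p\leq C\sum_{j\geq w}e^{-jt}\sup_N|(du)^\flat_j|.
    \end{align*}
\end{prop}

\begin{proof}
    The first estimate follows from (\ref{scaling}) and the choice of $k$. For the second, let $g=xa_t$. For $g'\in S$, a change of variables in (\ref{scaling}) gives a kernel $k^{g'}\in C_c^\infty(N,\End V)$, independent of $g$ and $u$, such that
    \begin{align*}
        \tau(g)^{-1}Pu(gg'o)=\tau(g')\langle k,g'^\star g^\star u\rangle=\langle k^{g'},g^\star u\rangle.
    \end{align*}
    This kernel depends smoothly on $g'$, with locally uniformly compact support. It has only weights $\geq w$, and $\langle k^{g'},v\rangle=v$ for constant $v$.

    For $Z\in\mf s$, let $k_Z$ be the derivative of $k^{\exp(\epsilon Z)}$ at $\epsilon=0$. Then $k_Z$ has only weights $\geq w$ and annihilates constants. Lemma \ref{elimination}, applied to its coordinates, gives $k_Z=b\psi_Z$, where $\psi_Z$ has only weights $\geq w$. Hence
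    \begin{align*}
        \tau(g)^{-1}\frac{d}{d\epsilon}Pu(g\exp(\epsilon Z)o)\Big\vert_{\epsilon=0}=\langle\psi_Z,g^\star du\rangle.
    \end{align*}
    Now apply (\ref{scaling}), with $Z$ running through a basis of $\mf s$ which is orthonormal in $T_oX$.
\end{proof}

\section{Vanishing of cohomology}\label{vanishing}

\noindent The group $H^1(\Gamma,W)$ vanishes if and only if every affine action $\gamma*v=\gamma v+c(\gamma)$ on $W$ has a fixed point. If a subgroup of finite index fixes a point, then $\Gamma$ fixes the barycentre of its orbit. For the vanishing theorems we may therefore assume that $\rho=\tau\kappa$ on $\Gamma$, and that $\Gamma$ is neat (\cite{Rag2}, Theorem 6.11).

\subsection*{Maps with bounded derivative}

\begin{prop}\label{primitive}
    Assume $w>0$, and let $f:X\to W$ be smooth with $|df|_p\leq1$ for all $p$. Then there is a unique $v\in W$ such that $\sup_p|f(p)-v|_p<\infty$.
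\end{prop}

\begin{proof}
    Put $u_s(y)=f(ya_so)$. A left invariant vector field on $N$ of weight $i$ has length $O(e^{-is})$ on the horosphere $Na_so$, and $\tau(a_s)$ acts on $V_m$ by $e^{ms}$. The bound on $df$ therefore gives, for all $j$ and $s$,
    \begin{align*}
        |(du_s)^\flat_j|\leq Ce^{js},\qquad |(\partial_su_s)^\flat_j|\leq Ce^{js}.
    \end{align*}
    Let $p=go$ with $g=xa_t$. For $s\leq t$, Proposition \ref{extension} yields
    \begin{align}\label{decay}
        |\partial_sPu_s(p)|_p\leq Ce^{-w(t-s)},\qquad |dPu_s|_p\leq Ce^{-w(t-s)}.
    \end{align}
    By the first estimate, $Pu_s$ converges as $s\to-\infty$. By the second, the limit is a constant $v$. Integrating the first estimate over $s\leq t$ gives $|Pu_t(p)-v|_p\leq C/w$.

    It remains to compare $Pu_t(p)$ with $f(p)$. Since $u_t(g\cdot y)=f(gyo)$ and $k$ reproduces constants,
    \begin{align*}
        \tau(g)^{-1}\big(Pu_t(p)-f(p)\big)=\int_Nk(y)\tau(y)^{-1}\tau(g)^{-1}\big(f(gyo)-f(go)\big)\,dy.
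    \end{align*}
    For $y\in\supp k$ the points $gyo$ and $go$ are a bounded distance apart, so the integral is bounded independently of $g$. This proves existence.

    The difference of two solutions has a bounded $\tau(G)$-orbit. It is therefore annihilated by $H$ and by all conjugates of $H$, which span $\mf g$. As $V^G=0$, it is zero.
\end{proof}

\subsection*{The cusps}

The manifold $\Gamma\backslash X$ is the union of a compact set and finitely many disjoint cusps (\cite{GR}). For each cusp we may replace $N$ and $H$ by conjugates under $K$, so that the cusp is the quotient of the horoball $\lbrace xa_to : t>t_0\rbrace$ by its stabilizer $\Lambda$. The group $\Lambda\cap N$ is cocompact in $N$ and has finite index in $\Lambda$. By neatness, $\Lambda\subset N$.

\begin{prop}\label{cusps}
    Let $w$ have either sign. Every affine action of $\Gamma$ on $W$ with linear part $\rho\otimes\pi$ admits a smooth equivariant map $f:X\to W$ such that $|df|_{xa_to}\leq Ce^{-wt}$ in each cusp.
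\end{prop}

\begin{proof}
    A partition of unity gives a smooth equivariant map $f_0$. Fix a cusp and put $u(y)=f_0(ya_{t_0}o)$. By (\ref{invariance}) and cocompactness of $\Lambda$ in $N$, the function $(du)^\flat$ is bounded. The map $Pu$ is $\Lambda$-equivariant by (\ref{equivariance}), and Proposition \ref{extension} gives $|dPu|_{xa_to}\leq Ce^{-wt}$ for $t\geq t_0$.

    Take a smooth function $\chi(t)$ equal to $0$ for $t\leq t_0+1$ and to $1$ for $t\geq t_0+2$. Replace $f_0$ by $(1-\chi)f_0+\chi Pu$ on the horoball, and extend this change equivariantly to its translates. Doing so for every cusp gives $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cohthm}]
    Given an affine action, take $f$ from Proposition \ref{cusps}. The function $|df|_p$ is $\Gamma$-invariant and continuous, and it is bounded in the cusps because $w>0$. It is therefore bounded on $X$. By Proposition \ref{primitive}, there is a unique $v$ for which $|f(p)-v|_p$ is bounded. Since
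    \begin{align*}
        |f(\gamma p)-\gamma*v|_{\gamma p}=|f(p)-v|_p,
    \end{align*}
    uniqueness gives $\gamma*v=v$ for all $\gamma\in\Gamma$.
\end{proof}

\subsection*{Hilbert coefficients}

For case (b) of Theorem \ref{mainthm}, we combine Proposition \ref{cusps} with the Bochner formula of Matsushima and Murakami \cite{MM}. For cocompact lattices the argument is that of \cite{Rag1} and \cite{FH2}. We include the short computation needed for $\Spin(n,1)$.

\begin{prop}\label{hilbert}
    Let $\Gamma$ be a lattice in $\Spin(n,1)$, $n\geq4$, and let $\rho$ almost extend to $\tau$. Assume that $\lambda_2>0$ for every highest weight of $\tau$. Then $H^1(\Gamma,V\otimes E)=0$ for every orthogonal representation of $\Gamma$ on a Hilbert space $E$.
\end{prop}

\begin{proof}
    We give $W$ the equivalent Hilbert tensor norm. It defines a flat bundle over $\Gamma\backslash X$ with fibre metric $|\cdot|_p$. Let $X_i=E_{0i}+E_{i0}$, $1\leq i\leq n$, be the standard orthonormal basis of $\mf p$, with dual basis $e^i$, and write $\tau_i=\tau(X_i)$.

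    Multiplying by $\tau(g)^{-1}$, we view bundle-valued $q$-forms as equivariant functions $G\to\Lambda^q\mf p^*\otimes W$. Then $d=\mathcal D+T$, where $\mathcal D=\sum e^i\wedge X_i$ involves left invariant differentiation, and $T=\sum e^i\wedge\tau_i$. Writing $\iota_i$ for contraction with $X_i$, the formal adjoints are $\mathcal D^*=-\sum\iota_iX_i$ and $T^*=\sum\iota_i\tau_i$. Thus
    \begin{align*}
        \mathcal DT^*+T^*\mathcal D=\sum_iX_i\tau_i=-(\mathcal D^*T+T\mathcal D^*).
    \end{align*}
    For smooth compactly supported forms it follows that
    \begin{align}\label{bochner}
        \|d\eta\|^2+\|d^*\eta\|^2\geq\|T\eta\|^2+\|T^*\eta\|^2.
    \end{align}

    We claim that in degrees $0$ and $1$ the right-hand side is at least $c\|\eta\|^2$ for some $c>0$. In degree $0$ this holds because $V^G=0$. In degree $1$ we have pointwise
    \begin{align}\label{quadratic}
        |T\eta|^2+|T^*\eta|^2=\sum_{i,j}|\tau_i\eta_j|^2+\sum_{i,j}\langle[\tau_i,\tau_j]\eta_j,\eta_i\rangle.
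    \end{align}
    To estimate this form, we may drop $E$ and take $V$ complex irreducible of highest weight $\lambda$. The Casimir eigenvalues of $G$ and $K=\Spin(n)$ are
    \begin{align*}
        c_G(\lambda)=\sum_i\lambda_i(\lambda_i+n+1-2i),\qquad c_K(\mu)=\sum_i\mu_i(\mu_i+n-2i).
    \end{align*}
    Let $\mu$ be a $K$-type of $V$, and $\nu$ a $K$-type of $\mf p^*\otimes\mu$. The Casimir operator of $K$ is $-\sum_{i<j}[X_i,X_j]^2$, and that of $G$ exceeds it by $\sum X_i^2$. Expanding the former on the tensor product shows that on this component the form (\ref{quadratic}) is given by the scalar
    \begin{align*}
        c_G(\lambda)-c_K(\mu)-\tfrac12\big(c_K(\nu)-c_K(\mu)-(n-1)\big).
    \end{align*}
    The branching rule gives $|\mu_i|\leq\lambda_i$ for $i\leq n/2$. Since $n\geq4$, this implies $c_G(\lambda)-c_K(\mu)\geq\lambda_1+\lambda_2$. The weight $\nu$ equals $\mu$ or differs from it by $\pm1$ in one entry, so $c_K(\nu)-c_K(\mu)\leq2\mu_1+n-1$. The scalar is therefore at least $\lambda_1+\lambda_2-\mu_1\geq\lambda_2>0$, which proves the claim.

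    Now consider an affine action, and take $f$ from Proposition \ref{cusps}. We have $w\geq-\frac12$, and the volume element in a cusp is $e^{-(n-1)t}dx\,dt$. Hence $df$ is a closed square integrable form on $\Gamma\backslash X$. Project it onto the closure of the differentials of compactly supported sections. By the estimate in degree $0$, the projection equals $d\phi$ for a square integrable section $\phi$.

    The remainder $\omega=df-d\phi$ is weakly closed and coclosed. It is smooth, by elliptic estimates applied to its coordinates in an orthonormal basis of $E$. For a compactly supported cutoff function $\chi$, the estimate in degree $1$ gives
    \begin{align*}
        c\|\chi\omega\|^2\leq\sup|d\chi|^2\,\|\omega\|^2.
    \end{align*}
    As $\Gamma\backslash X$ is complete, we may let $\chi\to1$ with $\sup|d\chi|\to0$, and so $\omega=0$. Thus $f-\phi$ is a constant equivariant map, that is, a fixed point.
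\end{proof}

\subsection*{Sharpness}

The next result is not needed later. It shows that case (b) cannot be absorbed into case (a) by improving Theorem \ref{cohthm}.

\begin{prop}\label{sharp}
    Let $\Gamma$ be a cocompact lattice in $\Spin(n,1)$ with $n\geq4$, in $\Sp(n,1)$ with $n\geq2$, or in $F_4^{-20}$. Let $\tau$ be irreducible and nontrivial with $w(\tau)\leq0$, and let $\rho=\tau|_\Gamma$. Then $H^1(\Gamma,V\otimes\ell^\infty(\Gamma))\neq0$.
\end{prop}

\begin{proof}
    For these groups $H^1(\mf n,V)$ has the single weight $w(\tau)$. Let $J>0$ be the largest weight of $V$, and choose $u:N\to V$ such that $u^\flat$ is a nonzero element of $C_c^\infty(N,V_J)$. Let $j<J$ be the largest weight of $(du)^\flat$. By (\ref{flatd}), $\partial(du)^\flat_j=0$. If $j>0$, we can therefore remove this component by adding an element of $C_c^\infty(N,V_j)$ to $u^\flat$. After finitely many steps $(du)^\flat$ has only weights $\leq0$, and $u^\flat_J$ is unchanged.

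    Put $f(xa_to)=\chi(t)u(x)$, where $\chi=1$ for $t\leq0$ and $\chi=0$ for $t\geq1$. Then $|df|_p$ is bounded. If $|f(p)-v|_p$ were bounded for some $v\in V$, letting $t\to-\infty$ would give $u^\flat_J(x)=(\tau(x)^{-1}v)_J$. This is impossible, since the right-hand side is a polynomial.

    Let $\Gamma$ act on functions $\Gamma\to V$ by $(\delta\phi)(\gamma)=\tau(\delta)\phi(\gamma\delta)$. The invariant functions are those of the form $\tau(\gamma)^{-1}v$. For $\phi(\gamma)=\tau(\gamma)^{-1}f(\gamma o)$, each $\delta\phi-\phi$ is bounded. By cocompactness and the previous paragraph, $\phi$ is not the sum of a bounded function and an invariant one. Hence the cocycle $\delta\mapsto\delta\phi-\phi$ is nontrivial.
\end{proof}

\section{Regularity of the conjugacy}\label{regularity}

\noindent In this section $\Gamma$ is any group. We need a regularity statement like that of \cite{GHS}, for actions which may be far from linear.

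\begin{prop}\label{smooth}
    Let $\alpha$ be a smooth action of $\Gamma$ on $\T^d$ with linear data $\rho$, and let $\alpha(\gamma_0)$ be Anosov. Assume that for every nonzero $\xi\in\R^d$ there is a conjugate $\gamma$ of $\gamma_0$ such that $\xi$ lies in neither the stable nor the unstable subspace of $\rho(\gamma)^\top$. Let $h$ be a homeomorphism homotopic to the identity, with H\"older inverse, which satisfies (\ref{conj}) for all $\gamma\in\Gamma$. Then $h$ is a smooth diffeomorphism.
\end{prop}

\subsection*{Paralinearization}

We write $\|\cdot\|$ for the supremum norm on $\T^d$. For $m\in C_c^\infty(\R^d)$ and $r>0$, let $m_r$ be the operator which multiplies the Fourier coefficient at $\xi\in\Z^d$ by $m(\xi/r)$. It is convolution with $r^d\check m(r\,\cdot)$, where $\check m$ is the inverse Fourier transform. Its norm is thus at most $\|\check m\|_{L^1}$, a quantity which does not change when $m$ is composed with an invertible linear map.

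Fix $\sigma\in C_c^\infty(\R^d)$ equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Put $\psi(\xi)=\sigma(\xi)-\sigma(2\xi)$ and $\Delta_j=\psi_{2^j}$. For $s>0$, let $\mathcal B^s$ be the space of continuous maps $u:\T^d\to\R^d$ with $\|\Delta_ju\|=O(2^{-js})$ as $j\to\infty$. Every H\"older map lies in some $\mathcal B^s$, and a map lying in all of them is smooth.

The following is a form of Bony's linearization formula (\cite{Bony}).

\begin{lem}\label{para}
    Let $u\in\mathcal B^s$, $g(x)=x+u(x)$ and $\epsilon=\min(\frac s2,\frac14)$. For $\phi\in C^\infty(\T^d,\R^d)$ and $m\in C_c^\infty(\R^d\setminus\lbrace0\rbrace)$, we have
    \begin{align*}
        \|m_r(\phi\circ g)-(D\phi\circ g)\,m_ru\|=O(r^{-s-\epsilon})\qquad\text{as }r\to\infty.
    \end{align*}
\end{lem}

\begin{proof}
    Let $R=r^{3/4}$, $u_0=\sigma_Ru$ and $u_1=u-u_0$, so that $\|u_1\|=O(R^{-s})$. Put $g_0(x)=x+u_0(x)$ and $a=D\phi\circ g_0$. Taylor's formula gives
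    \begin{align*}
        \phi\circ g=\phi\circ g_0+au_1+O(r^{-3s/2}).
    \end{align*}
    The derivatives of order $l$ of $u_0$ are $O(R^l)$, and hence so are those of $\phi\circ g_0$ and $a$. It follows that $m_r(\phi\circ g_0)$ decays faster than any power of $r$, as does $a-\sigma_{cr}a$ for any fixed $c>0$.

    Choose $m'\in C_c^\infty(\R^d\setminus\lbrace0\rbrace)$ equal to $1$ near $\supp m$, and put $u'=m'_ru$. Then $\|u'\|=O(r^{-s})$, $m_ru'=m_ru$, and $u'=m'_ru_1$ for large $r$. If $c$ is small, comparing Fourier supports shows that $m_r\big((\sigma_{cr}a)(u_1-u')\big)=0$. Up to a rapidly decaying error, we may thus replace $m_r(au_1)$ by $m_r(au')$. Since $a$ has Lipschitz constant $O(R)$ and the kernel of $m_r$ has first absolute moment $O(r^{-1})$,
    \begin{align*}
        m_r(au')=a\,m_ru+O(r^{-s-1/4}).
    \end{align*}
    Finally, replacing $a$ by $D\phi\circ g$ in the last expression costs $O(R^{-s}r^{-s})$.
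\end{proof}

\subsection*{Proof of Proposition \ref{smooth}}

Lift $h^{-1}$ to a map $g(x)=x+u(x)$ with $u$ periodic, so that $u\in\mathcal B^s$ for some $s>0$. We will show that $u\in\mathcal B^{s+\epsilon}$, with $\epsilon$ as in Lemma \ref{para}.

Let $\gamma\in\Gamma$ and $B=\rho(\gamma)$. For a suitable lift $x\mapsto Bx+\phi(x)$ of $\alpha(\gamma)$, equation (\ref{conj}) becomes $u\circ B=Bu+\phi\circ g$. Lemma \ref{para} gives, uniformly in $x$,
\begin{align}\label{transport}
    D\alpha(\gamma)_{g(x)}\,m_ru(x)=m_r(u\circ B)(x)+O(r^{-s-\epsilon}).
\end{align}
On Fourier series, one also sees that
\begin{align}\label{shift}
    m_r(u\circ B)=\big((m\circ B^\top)_r\,u\big)\circ B.
\end{align}

By our assumption and a partition of unity, $\psi$ is a finite sum of functions $m^i\in C_c^\infty(\R^d\setminus\lbrace0\rbrace)$ with the following property. For each $i$ there is a conjugate $\gamma_i$ of $\gamma_0$ such that $\supp m^i$ is disjoint from the stable and unstable subspaces of $\rho(\gamma_i)^\top$. Put $C_0=\sum_i\|\check m^i\|_{L^1}$, and choose $L$ so large that $1+C_0/L<2^s$. Each $\alpha(\gamma_i)$ is Anosov and each $\rho(\gamma_i)$ is hyperbolic. We can therefore fix an integer $l$ such that for all $i$:
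\begin{itemize}
    \item[(i)] every tangent vector $v$ satisfies $\max_\pm|D\alpha(\gamma_i^{\pm l})v|\geq L|v|$;
    \item[(ii)] both functions $m^i\circ\rho(\gamma_i^{\pm l})^\top$ are supported in $\lbrace|\xi|\geq4\rbrace$.
\end{itemize}

Let $U_j=\sum_{j'\geq j}\|\Delta_{j'}u\|$, and take $r=2^j$. By (ii), the multipliers in (\ref{shift}) for $m=m^i$ and $B=\rho(\gamma_i^{\pm l})$ see only $u-\sigma_ru=\sum_{j'>j}\Delta_{j'}u$. Hence
\begin{align*}
    \big\|m^i_r\big(u\circ\rho(\gamma_i^{\pm l})\big)\big\|\leq\|\check m^i\|_{L^1}\,U_{j+1},
\end{align*}
with a constant that does not depend on $l$. At each $x$, apply (i) to the vector $v=m^i_ru(x)$ based at $g(x)$, and use (\ref{transport}). Summing over $i$ gives
\begin{align*}
    L\|\Delta_ju\|\leq C_0U_{j+1}+O(2^{-j(s+\epsilon)}),
\end{align*}
and therefore
\begin{align*}
    U_j\leq(1+C_0/L)\,U_{j+1}+O(2^{-j(s+\epsilon)}).
\end{align*}
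We iterate this inequality $q$ times. Since $U_j=O(2^{-js})$ and $1+C_0/L<2^s$, the term $(1+C_0/L)^qU_{j+q}$ tends to zero as $q\to\infty$, while the errors form a convergent geometric series. Thus $U_j=O(2^{-j(s+\epsilon)})$, as claimed. Repeating the argument shows that $u$ lies in every $\mathcal B^s$, so $h^{-1}$ is smooth.

It remains to show that $J=|\det Dg|$ has no zeros. With $B=\rho(\gamma_0)$ we have
\begin{align*}
    J(Bx)=|\det D\alpha(\gamma_0)_{g(x)}|\,J(x).
\end{align*}
The set where $J\neq0$ is open and $B$-invariant, and it is nonempty because $h^{-1}$ has degree one. By ergodicity of $B$ it has full measure. So $\log J$ is a measurable solution of a cohomological equation with smooth data over a hyperbolic automorphism. By Liv\v sic's theorem \cite{Livsic}, such a solution agrees almost everywhere with a continuous real-valued function. Since $J$ is continuous, it is positive everywhere, and $h$ is a diffeomorphism. \qed

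\section{Proof of the main theorem}\label{conclusion}

\subsection*{The obstruction cocycle}

Let $M$, $\alpha$, $\rho$ and $h_0$ be as in Theorem \ref{topthm}, for the moment with no condition on $w(\tau)$. Put $V=\R^d$ and $E=C(M)/\R$. With the quotient norm, $E$ is a Banach space on which $\Gamma$ acts isometrically.

A map $M\to\T^d$ is homotopic to $h_0$ exactly when its difference from $h_0$ lifts to $V$. As $M$ is connected, the lift is unique up to a constant. Hence the maps homotopic to $h_0$, taken modulo translations of $\T^d$, form an affine space $\mathcal A$ over $C(M,V)/V=V\otimes E$. The formula
\begin{align*}
    \gamma*h=\rho(\gamma)\circ h\circ\alpha(\gamma)^{-1}
\end{align*}
defines an affine action on $\mathcal A$ whose linear part is the tensor product representation. The class of $h$ is fixed if and only if there are $b_\gamma\in\T^d$ with
\begin{align}\label{affine}
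    h\circ\alpha(\gamma)=\rho(\gamma)\circ h+b_\gamma,\qquad\gamma\in\Gamma.
\end{align}
In that case $b$ is a cocycle, so $z\mapsto\rho(\gamma)z+b_\gamma$ is an action on $\T^d$.

\begin{lem}\label{virtual}
    Assume (\ref{affine}) and $H^1(\Gamma,V)=0$. After composing $h$ with a translation, we have $b_\gamma=0$ on a subgroup of finite index.
\end{lem}

\begin{proof}
    Since $\Gamma$ is finitely generated, $Z^1(\Gamma,\T^d)$ is a closed subgroup of a torus, with Lie algebra $Z^1(\Gamma,V)=B^1(\Gamma,V)$. Its identity component therefore consists of coboundaries, and $qb$ is a coboundary for some integer $q\geq1$. As $\T^d$ is divisible, we can translate $h$ so that $qb=0$. The affine action then preserves the finite set of $q$-torsion points, and the stabilizer of $0$ is the required subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{topthm}]
    Theorem \ref{cohthm} gives a fixed point in $\mathcal A$. With $\R$ in place of $E$, it also gives $H^1(\Gamma,V)=0$, so Lemma \ref{virtual} applies.
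\end{proof}

\subsection*{Reduction to tori}

From now on we are in the setting of Theorem \ref{mainthm}, with $\alpha(\gamma_0)$ Anosov. Let $\mf u$ be the nilpotent Lie algebra of $M$. Then $V=H_1(M,\R)$ is $\mf u/[\mf u,\mf u]$, and the outer action of $\Gamma$ on $\pi_1(M)$ induces an action on each quotient of the lower central series of $\mf u$. By Manning's theorem \cite{Manning}, $\gamma_0$ has no eigenvalue of modulus one on any of these quotients. Lemma \ref{spinorial} then shows that all highest weights of $\tau$ are half-integral. In particular, they have $\lambda_2\geq\frac12$, and in case (a) they have $\lambda_2\geq\frac32$.

The bracket maps $\Lambda^2V$ equivariantly onto $V'=[\mf u,\mf u]/[\mf u,[\mf u,\mf u]]$. Its kernel is $\tau(G)$-invariant by Lemma \ref{zariski}, so the representation on $V'$ almost extends to a quotient of $\Lambda^2\tau$. All highest weights of $\Lambda^2\tau$ have integer entries, and Lemma \ref{spinorial} forces $V'=0$. Hence $\mf u$ is abelian and $M=\T^d$.

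\subsection*{A common conjugacy}

By \cite{Franks} and \cite{Manning}, there is a homeomorphism $h$ homotopic to the identity with $h\circ\alpha(\gamma_0)=\rho(\gamma_0)\circ h$. Its inverse is H\"older (\cite{KH}, Theorem 19.1.2). Consider the cocycle
\begin{align*}
    c(\gamma)=\gamma*h-h\in V\otimes E,
\end{align*}
which vanishes at $\gamma_0$. We show that it vanishes identically.

In case (a), put $E'=E$. In case (b), put $E'=L^2(M,\mu)/\R$, where $\mu$ is the invariant measure. The natural map $E\to E'$ is equivariant, and it is injective because $\mu$ has full support. We have
\begin{align*}
    H^1(\Gamma,V\otimes E')=0\qquad\text{and}\qquad H^1(\Gamma,V)=0,
\end{align*}
by Theorem \ref{cohthm} in case (a), where $w(\tau)\geq\frac12$, and by Proposition \ref{hilbert} in case (b).

Thus $c(\gamma)=\gamma v-v$ for some $v\in V\otimes E'$, and $v$ is fixed by $\gamma_0$. Since $\gamma_0$ acts isometrically on $E'$, the vectors $(\rho(\gamma_0)^l\otimes1)v$, $l\in\Z$, are bounded. As $\rho(\gamma_0)$ is hyperbolic, this forces $v=0$. Hence $c=0$, and $h$ satisfies (\ref{affine}). By Lemma \ref{virtual}, after translating $h$ we have (\ref{conj}) on a subgroup $\Gamma'$ of finite index.

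\subsection*{Smoothness}

Shrinking $\Gamma'$ and replacing $\gamma_0$ by a power, we may assume that $\gamma_0\in\Gamma'$ and that $\rho=\tau\kappa$ on $\Gamma'$. We verify the hypothesis of Proposition \ref{smooth} for $\Gamma'$. Let $V^+$ and $V^-$ be the unstable and stable subspaces of $\rho(\gamma_0)^\top$. They are also those of $\tau(\gamma_0)^\top$, because $\kappa$ is bounded and commutes with $\tau$.

If the hypothesis failed for some $\xi\neq0$, then $\rho(\Gamma')^\top\xi$ would lie in $V^+\cup V^-$. By Lemma \ref{zariski}, so would $\tau(G)^\top\xi$. This orbit is connected and avoids $0$, so it lies in just one of the two subspaces. Its span is then a nonzero representation of $G$ on which $\gamma_0$ has determinant of modulus different from one. This is impossible, since $G$ has no nontrivial characters.

Proposition \ref{smooth} now shows that $h$ is a smooth diffeomorphism, which completes the proof of Theorem \ref{mainthm}.

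\section{Appendix}

\noindent We record the standard arithmetic construction which provides actions satisfying the hypotheses of Theorem \ref{mainthm}.

\begin{prop}
    Let $n\geq4$, and let $\lambda$ be a half-integral highest weight. There are a lattice $\Gamma$ in $\Spin(n,1)$ and a linear Anosov action $\rho:\Gamma\to\GL(d,\Z)$ which almost extends to a representation whose highest weights all equal $\lambda$, up to the sign of the last entry when $n$ is odd. The lattice can be chosen cocompact or non-cocompact.
\end{prop}

\begin{proof}
    Let $(F,a)$ be $(\Q(\sqrt2),\sqrt2)$ or $(\Q,1)$. Let $\mathbf G$ be the restriction of scalars from $F$ to $\Q$ of the spin group of the form $x_1^2+\dots+x_n^2-ax_0^2$. Then $\mathbf G(\R)$ is $\Spin(n,1)\times\Spin(n+1)$ in the first case and $\Spin(n,1)$ in the second. Torsion-free arithmetic subgroups project isomorphically to lattices in $\Spin(n,1)$, which are cocompact exactly in the first case.

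    Take the irreducible representation of $\mathbf G(\C)$ with highest weight $\lambda$ on each simple factor. It is defined over a number field, and restricting scalars gives a representation over $\Q$ whose complex constituents are its Galois conjugates. The Galois action permutes the simple factors and, for odd $n$, may change the sign of the last entry of a highest weight. Let $\Gamma$ be a torsion-free arithmetic subgroup preserving a lattice in this rational representation.

    The resulting action has the form $\rho=\tau\kappa$, where $\tau$ is the restriction to $\Spin(n,1)$ and $\kappa$ comes from the compact factor, if there is one. If $\gamma\in\Gamma$ is loxodromic with translation length $t>0$, the eigenvalues of $\rho(\gamma)$ have moduli $e^{jt}$ with $j\in\frac12+\Z$. Hence $\rho(\gamma)$ is Anosov.
\end{proof}

\noindent For example, $\lambda=(\frac32,\frac32,\frac12,\dots,\frac12)$ gives actions covered by case (a) for every $n\geq4$, and the spin representation gives actions covered by case (b).

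\end{document}
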